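\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{tm}{Theorem}
\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\Mb}{\overline{M}}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\ev}{\mathrm{ev}}
\begin{document}
\title{Lang's Conjectures for Rational Plane Curves through Generic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Summary}

Fix $d\geq 3$. Let $\Mb=\Mb_{0,n}(\PP^2,d)$ be Kontsevich's space of stable maps, and let $M\subset \Mb$ be the open set of maps which have domain $\PP^1$ and are birational onto their image. Write
$$\ev:\Mb\to X=(\PP^2)^n$$
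for the evaluation map. A configuration $P=(p_1,\ldots,p_n)\in X(\CC)$ is called {\em generic} if its $2n$ affine coordinates are algebraically independent over $\QQ$. A very general configuration is generic. Set
$$Y_P=\ev^{-1}(P),\qquad Y_P^\circ=Y_P\cap M.$$
A point of $Y^\circ_P$ is an irreducible rational curve of degree $d$ through $p_1,\ldots,p_n$, together with a branch at each $p_i$. For generic $P$ and $n\leq 3d-1$, the set $Y_P^\circ$ is nonsingular of dimension $3d-1-n$ and is dense in $Y_P$.

For $n=3d-1$, the points of $Y_P$ are counted by Kontsevich's formula. For $n=3d-2$, $Y_P$ is the curve $\tilde C_d$ of Pandharipande [P1], who found its genus from the canonical class of $\Mb$. The genus is $3,\ 725,\ 166545,\ldots$ for $d=3,4,5,\ldots$, so these curves have finitely many points over any finitely generated field. In higher dimension, the canonical class alone is not known to have such consequences. Lang [L] conjectured that, outside a proper closed subset, a variety of general type has only subvarieties of general type, and has only finitely many points over any finitely generated field. We prove both statements for $Y_P$ in dimensions up to $d-1-\sqrt{2d}$, with the explicit closed subset $Y_P\setminus Y_P^\circ$.

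\begin{tm}\label{geo}
Let $n\geq 2d+\sqrt{2d}$, and let $A$ be an ample divisor on $\Mb$. There is an $\epsilon>0$ with the following property. Let $P$ be generic, let $B\subset Y_P$ be a positive dimensional subvariety meeting $Y^\circ_P$, and let $\tilde B$ be a resolution of $B$. Then $K_{\tilde B}-\epsilon A$ is $\QQ$-effective. In particular, $B$ is of general type.

If $B$ is a curve of geometric genus $g$, and $\deg B$ is the number of its members through a further general point of $\PP^2$, then
$$2g-2\ \geq\ \frac{(n-2d+1)(n-2d+2)}{2d^2}\,\deg B .$$
\end{tm}

\begin{tm}\label{arith}
Let $n\geq 2d+\sqrt{2d}$, and let $P$ be generic. For every finitely generated field $k\subset\CC$ containing the coordinates of $P$, the set $Y_P^\circ(k)$ is finite.
\end{tm}

\noindent
For example, only finitely many rational curves of degree $d$ are defined over $k$, pass through all the $p_i$, and are nonsingular there.

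The bound on $n$ is asymptotically sharp. For $n\leq 2d$, the variety $Y_P^\circ$ contains a rational surface defined over $\QQ(P)$, so both theorems fail (Proposition \ref{sharp}). It also follows that interpolating $n$ generic points {\em without extending the ground field} requires a rational curve of degree asymptotic to $n/2$, although degree about $n/3$ suffices over the algebraic closure (Proposition \ref{interp}). We do not settle the range $2d<n<2d+\sqrt{2d}$. The method says nothing about entire curves, or about configurations defined over number fields.

Both theorems come from a lower bound for the canonical class of {\em every} subvariety of $\Mb$ which meets $M$ and dominates $X$ (Proposition \ref{main}). The idea of studying a subvariety of a general fiber through the family that it sweeps out is due to Clemens, Ein, and Voisin ([C], [E], [V]). Finiteness is then deduced from a height bound and a rigidity statement, following Grauert [G] and Noguchi [N]. The arguments of [C], [E], [V] concern universal hypersurfaces and complete intersections, and rest on global generation of a twisted tangent bundle. Here that input is replaced by the constructions of sections \ref{proj} and \ref{tang}. The determinant estimate in section \ref{tang} is a relative of the known inequalities among the scrollar invariants of a primitive cover (see [V-V]).

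Apart from [P1], the closest earlier work known to us is that of Holmes and Rome [H-R] on fields of definition when $n=3d-1$, and that of Wang [W] on logarithmic hyperbolicity of $\Mb_{0,n}$. Known cases of Lang's finiteness conjecture over function fields are surveyed in [X].

\section{The Canonical Class of Subvarieties of $\Mb_{0,n}(\PP^2,d)$}

Varieties are complex unless stated otherwise. The space $\Mb$ is projective, normal, and $\QQ$-factorial, of dimension $3d-1+n$ ([F-P]). The following divisors on $\Mb$ will be used.
\begin{enumerate}
\item[(i.)] $\LL_i=\ev_i^*\OO(1)$, and $\LL=\sum_i\LL_i$.
\item[(ii.)] $\HH$ is the divisor of maps through a fixed point of $\PP^2$.
\item[(iii.)] For $0\leq i\leq d/2$, $\Delta_i$ is the reduced sum of the boundary components on which the degree splits as $i+(d-i)$. Let $\Delta_+=\sum_{i\geq1}\Delta_i$.
\item[(iv.)] For a line $\ell\subset\PP^2$, $\TT_\ell$ is the divisor of maps not transverse to $\ell$. Here a map is transverse if the preimage of $\ell$ consists of $d$ reduced, nonsingular points of the domain. The class of $\TT_\ell$ is $\TT$.
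\end{enumerate}
By [P2, Proposition 1], the $\LL_i$, $\HH$, and the boundary components span $\mathrm{Pic}(\Mb)\otimes\QQ$. By [P2, Lemma 2.3.1],
\begin{equation}\label{T}
\TT=\frac{d-1}{d}\,\HH+\sum_{i\geq 1}\frac{i(d-i)}{d}\,\Delta_i .
\end{equation}
We also need [P1, Proposition 1]. If $D_s\subset\Mb_{0,j}$ is the reduced sum of the boundary components on which the markings split as $s+(j-s)$, then
\begin{equation}\label{K}
K_{\Mb_{0,j}}=\sum_{s=2}^{[j/2]}\Big(\frac{s(j-s)}{j-1}-2\Big)D_s .
\end{equation}

Let $W$ be a nonsingular, irreducible, projective variety. A rational map $\phi:W\dashrightarrow\Mb$ is {\em admissible} if it sends a general point of $W$ to a point of $M$ at which the $n$ evaluations are distinct. Since $\phi$ is defined in codimension 1, $\QQ$-divisor classes on $\Mb$ pull back to $W$. They are denoted there by the same letters. For $\QQ$-divisor classes on $W$, the notation $D\geq D'$ means that $D-D'$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor. If $\phi$ is admissible, the $\LL_i$, $\HH$, and all boundary components are $\geq0$ on $W$.

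\begin{pr}\label{main}
Let $n\geq 2d+\sqrt{2d}$, and let $\phi:W\dashrightarrow\Mb$ be admissible. Let $\FF\subset T_W$ be a coherent subsheaf of rank $2n+m$, $m\geq0$, on which $d\phi$ is generically injective. Put $e=n-2d+1+m$. Then
$$-c_1(\FF)+9\LL\ \geq\ \frac{e(e-1)}{2d^2}\,\HH+\frac{1}{2d^2n}\,\Delta_+ .$$
\end{pr}

\begin{pr}\label{ample}
Let $A$ be ample on $\Mb$. There is a rational $\epsilon>0$, depending only on $d$, $n$, and $A$, such that under the hypotheses of Proposition \ref{main},
$$-c_1(\FF)+10\LL\ \geq\ \epsilon A .$$
\end{pr}

\noindent
The basic case is that of a resolution $W$ of a subvariety of $\Mb$ which meets $M$ and dominates $X$. Taking $\FF=T_W$ gives $K_W+10\LL\geq\epsilon A$. Smaller subsheaves are needed for the applications.

\section{Bounding The Canonical Class}

Let $\phi$ and $\FF$ be as in Proposition \ref{main}. Until section \ref{end}, only the weaker assumption $n\geq 2d+1$ is used. Note that $n\leq 3d-1$, since $2n\leq\dim M$.

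Closed subsets of codimension 2 in $W$ affect neither divisor classes nor effectivity, and will be removed without comment. Thus $\phi$ is a morphism, and the torsion free sheaves below are locally free. Let $\KK=\CC(W)$ and $W^\circ=\phi^{-1}(M)$.

Place the first three markings at three fixed points of $\PP^1$. This identifies $M$ with an open subset of $\PP^{3d+2}\times M_{0,n}$. The map $\phi$ then consists of markings $t_i:W^\circ\to\PP^1$ and a morphism
$$F=(x:y:z):W^\circ\times\PP^1\to\PP^2 .$$
We use $x,y,z$ both for coordinates on $\PP^2$ and for the binary forms of degree $d$ over $\KK$ which define $F$. A vector field $v$ on $W$ is regarded as a vector field on $W\times\PP^1$ with no component along $\PP^1$. It acts on binary forms through their coefficients.

\subsection{The markings}
Let $\FF_0\subset\FF$ be the subsheaf of vector fields $v$ with $v(t_i)=0$ for all $i$. Define $j$ by $\mathrm{rank}\,\FF/\FF_0=j-3$. Then $j\leq n$. Since $\FF_0$ injects generically into the tangent space of $\PP^{3d+2}$, we also have
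$$j\geq 2n-3d+1\geq d+3 .$$

\begin{lm}\label{one}
$\displaystyle -c_1(\FF/\FF_0)\ \geq\ -\frac{2}{j-1}\,\Delta_+-6\LL .$
\end{lm}

\begin{proof}
Choose $j-3$ markings whose differentials are generically independent on $\FF$, and add the first three markings. Forgetting the map and the remaining markings gives $\rho:W\to\Mb_{0,j}$. The induced map $\FF/\FF_0\to\rho^*T_{\Mb_{0,j}}$ is generically an isomorphism. Hence $-c_1(\FF/\FF_0)\geq\rho^*K_{\Mb_{0,j}}$.

Every coefficient in (\ref{K}) is at least $-2/(j-1)$. The boundary of $\Mb_{0,j}$ pulls back to a reduced sum of boundary components of $\Mb$. Therefore
$$\rho^*K_{\Mb_{0,j}}\geq-\frac2{j-1}(\Delta_++\Delta_0).$$
For a general point $a\in\PP^2$, the product $\prod_{i<i'}\det(\ev_i,\ev_{i'},a)$ is a section of $(n-1)\LL$ on $\Mb$. It vanishes on $\Delta_0$, but not identically on $\phi(W)$. So, on $W$,
\begin{equation}\label{D0}
\Delta_0\leq(n-1)\LL .
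\end{equation}
Finally, $2(n-1)/(j-1)\leq(6d-4)/(d+2)<6$.
\end{proof}

The loss along $\Delta_+$ is only of order $1/d$. It will be recovered from $\FF_0$.

\subsection{Projection from a point}\label{proj}
Choose a point $q\in\PP^2(\CC)$ satisfying three conditions.
\begin{enumerate}
\item[(1.)] The point $q$ does not lie on the image of the stable map $\phi(w)$, when $w$ is a general point of $W$ or of any divisorial component of $W\setminus W^\circ$.
\item[(2.)] Each $\ev_i^{-1}(q)$ has codimension at least 2 in $W$.
\item[(3.)] The projection from $q$ of the curve $F(\PP^1_{\overline\KK})$ has the full symmetric group $S_d$ as monodromy group.
\end{enumerate}
All three hold for general $q$. For (3), recall that the general line section of an irreducible plane curve in characteristic 0 has monodromy $S_d$ ([ACGH, III.1]). By the Lefschetz theorem for fundamental groups, a general pencil of lines has the same monodromy.

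Choose coordinates with $q=(0:0:1)$. Consider the rational functions $\xi=x/y$ and $\zeta=z/y$ on $W\times\PP^1$. For $v'\in\FF_0$, define a binary form of degree $2d$:
$$h_{v'}=y^2\,v'(\xi)=y\,v'(x)-x\,v'(y).$$
Let $\FF_1\subset\FF_0$ be the subsheaf on which this form vanishes. By (1), the forms $x,y$ are coprime over $\KK$. So for $v\in\FF_1$ there is a $c\in\KK$ with $v(x)=cx$ and $v(y)=cy$. Hence
$$g_v=y\,v(\zeta)=v(z)-cz$$
is a binary form of degree $d$. Define
$$\GG=\big\{(v,v')\in\FF_1\oplus(\FF_0/\FF_1)\ :\ z\,g_v=h_{v'},\ \ g_v(t_1)=0\big\},$$
and let $u$ be the rank of $\GG$.

\begin{lm}\label{two}
The map $(v,v')\mapsto g_v$ is injective on $\GG$. Moreover,
$$u\geq e+n-j,\qquad -c_1(\FF_0)\geq-c_1(\GG)-3\LL .$$
\end{lm}

\begin{proof}
If $g_v=0$, then $v$ annihilates $\xi$, $\zeta$, and all the $t_i$. So $d\phi(v)=0$ and $v=0$. Then $h_{v'}=0$, which means $v'=0$ in $\FF_0/\FF_1$.

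The values $g_v(t_i)$ and $h_{v'}(t_i)$ are rational sections of $\LL_i$ and $2\LL_i$. We claim they are regular wherever $v$ and $v'$ are. Since $v'(t_i)=0$, the value $h_{v'}(t_i)$ is the contraction of $d\,\ev_i(v')$ with
$$y\,dx-x\,dy\in H^0(\Omega_{\PP^2}(2)).$$
Similarly $d\,\ev_i(v)=g_v(t_i)\,\partial_z$, where $\partial_z\in H^0(T_{\PP^2}(-1))$ vanishes only at $q$. The claim follows by (2). We obtain a map of sheaves
\begin{align*}
\beta:\FF_1\oplus(\FF_0/\FF_1)&\to\OO(\LL_1)\oplus\bigoplus_{i=1}^n\OO(2\LL_i),\\
(v,v')&\mapsto\Big(g_v(t_1),\ \big((zg_v-h_{v'})(t_i)\big)_i\Big).
\end{align*}

The form $zg_v-h_{v'}$ has degree $2d$. Therefore $\beta$ has rank at most $2d+2$. Since $n\geq2d+1$, the kernel of $\beta$ is exactly $\GG$. Hence
$$u\geq(2n+m)-(j-3)-(2d+2)=e+n-j .$$
The image of $\beta$ injects into a partial sum of the target having the same rank. So $c_1(\mathrm{im}\,\beta)\leq3\LL$. Finally, $c_1(\FF_0)=c_1(\GG)+c_1(\mathrm{im}\,\beta)$.
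\end{proof}

\subsection{The tangency divisor}\label{tang}

\begin{lm}\label{three}
We have $u\leq d$ and
$$-c_1(\GG)\ \geq\ \frac{u(u-1)}{2d(d-1)}\,\TT .$$
\end{lm}

\begin{proof}
By Lemma \ref{two}, $u\geq 2$. Let $(v_a,v_a')$, $1\leq a\leq u$, be a local basis of $\GG$. Let $\tau_1,\ldots,\tau_d$ be the roots of $x-\lambda y$, and consider
$$\Theta=\prod_{S\subset\{1,\ldots,d\},\ |S|=u}\Big(\det\big(v_a(\zeta)(\tau_s)\big)_{1\leq a\leq u,\ s\in S}\Big)^2 .$$

First let $\lambda$ be an indeterminate. Then $\Theta\in\KK(\lambda)$, by symmetry in the roots. A form of degree $d$ vanishing at all the $\tau_s$ is a multiple of $x-\lambda y$, and $x-\lambda y$ does not vanish at $t_1$. The forms $g_{v_a}$ are independent and do vanish at $t_1$. So the $u\times d$ matrix with entries
$$v_a(\zeta)(\tau_s)=g_{v_a}(\tau_s)/y(\tau_s)$$
has rank $u$. In particular $u\leq d$, and some maximal minor is nonzero. By (3), the Galois group permutes the maximal minors transitively up to sign. Thus all are nonzero, and $\Theta\neq0$.

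Now specialize $\lambda$ to a general complex number, and let $\ell$ be the line $x=\lambda y$. Then $\Theta$ remains nonzero. By (1), $\ell$ is transverse to $\phi(w)$ when $w$ is a general point of $W$ or of a divisorial component of $W\setminus W^\circ$. Hence every component of $\phi^*\TT_\ell$ meets $W^\circ$. Replacing $x$ by $x-\lambda y$ changes none of $h_{v'}$, $g_v$, $\GG$. So we may assume $\ell=\{x=0\}$.

The expression $\Theta$ defines a nonzero rational section of $(\det\GG)^{-2\binom du}$. We claim that, for every prime divisor $E\subset W$,
\begin{equation}\label{ord}
\mathrm{ord}_E\,\Theta\ \geq\ \binom{d-2}{u-2}\,\mathrm{ord}_E\,\phi^*\TT_\ell .
\end{equation}
Since $\binom{d-2}{u-2}/\binom du=u(u-1)/d(d-1)$, the claim proves the Lemma. Take the basis $(v_a,v'_a)$ at the generic point of $E$, and lift each $v_a'$ to a regular section of $\FF_0$. There are two cases.

\medskip
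{\em Case 1: $E$ meets $W^\circ$.} Let $\OO_E$ be the local ring of $E$. Scale $x,y,z$ to have coefficients in $\OO_E$ and no common zero modulo $E$. The form $x$ is nonzero modulo $E$, since a curve in $M$ does not lie in a line. Choose an affine coordinate $t$ on $\PP^1$ for which the leading coefficient of $x$ is a unit. Then
$$R=\OO_E[t]/(x)$$
is free of rank $d$ over $\OO_E$, and $y,z$ generate the unit ideal of $R$.

The element $y$ is invertible in $R\otimes\KK$. So $v_a(\zeta)=g_{v_a}/y$ defines an element $f_a\in R\otimes\KK$. We have
$$y^2f_a=y\,v_a(z)-z\,v_a(y)\in R .$$
Reducing the equation $zg_{v_a}=h_{v_a'}$ modulo $x$ gives
$$zf_a=v'_a(x)\in R .$$
Therefore $f_a\in R$. That is, $f_a$ is represented by a polynomial in $\OO_E[t]$.

It follows that the quotient of $\det(f_a(\tau_s))_{s\in S}$ by the Vandermonde determinant of $\{\tau_s\}_{s\in S}$ is integral over $\OO_E$. Each pair of roots lies in $\binom{d-2}{u-2}$ of the sets $S$. So $\Theta$ is divisible in $\OO_E$ by this power of the discriminant of $x$. The discriminant is a local equation of $\TT_\ell$ on $M$, and (\ref{ord}) follows.

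\medskip
{\em Case 2: $E\subset W\setminus W^\circ$.} The right side of (\ref{ord}) is zero. It suffices to show that the values $v_a(\zeta)(\tau_s)$ remain bounded near a general point $w_0\in E$.

By (1), there is an analytic neighborhood $N$ of $w_0$ such that the images of all the stable maps $\phi(w)$, $w\in N$, avoid a fixed neighborhood of $q$. The only pole of $z/y$ on $\ell$ is $q$. Hence there is a constant $C$ such that
\begin{equation}\label{bdd}
|\zeta(w,\tau)|\leq C\quad\text{whenever } w\in N\cap W^\circ\text{ and }F(w,\tau)\in\ell .
\end{equation}
The vector field $v_a$ is holomorphic near $w_0$. So there are $r>0$ and a smaller neighborhood $N'$ such that the flow line $w(\sigma)$ of $v_a$ from any $w\in N'$ is defined and stays in $N$ for $\sigma\in\CC$, $|\sigma|<r$.

Let $w\in N'\cap W^\circ$ and $F(w,\tau)\in\ell$. Outside a discrete set of $\sigma$, the point $w(\sigma)$ lies in $W^\circ$. Since $v_a(\xi)=0$, the rational function $\xi(w(\sigma),\cdot\,)$ on $\PP^1$ does not depend on $\sigma$. Thus $F(w(\sigma),\tau)$ stays on $\ell$. By (\ref{bdd}), the function $\sigma\mapsto\zeta(w(\sigma),\tau)$ extends holomorphically to the disk $|\sigma|<r$ and is bounded by $C$. Its derivative at $0$ is $v_a(\zeta)(w,\tau)$. Cauchy's estimate gives $|v_a(\zeta)(w,\tau)|\leq C/r$.
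\end{proof}

\subsection{Proof of the Propositions}\label{end}
By (\ref{T}), $\TT\geq\frac{d-1}{d}(\HH+\Delta_+)$ on $W$. Adding Lemmas \ref{one}, \ref{two}, and \ref{three} gives
\begin{equation}\label{sum}
-c_1(\FF)+9\LL\ \geq\ \frac{u(u-1)}{2d^2}\,\HH+\Big(\frac{u(u-1)}{2d^2}-\frac2{j-1}\Big)\Delta_+ .
\end{equation}
Put $s=n-j\geq0$. Then $e+s\leq u\leq d\leq n-1$, so
$$u(j-1)\geq(e+s)(n-1-s)=e(n-1)+s(n-1-e-s)\geq e(n-1).$$
Now use $n\geq2d+\sqrt{2d}$, which gives $e-1\geq\sqrt{2d}$. We find
$$u(u-1)(j-1)\geq e(e-1)(n-1)>4d^2 .$$
Both ends are integers, so the coefficient of $\Delta_+$ in (\ref{sum}) is at least $1/(2d^2(j-1))$. Since $u\geq e$ and $j\leq n$, Proposition \ref{main} is proven.

Express $A$ in terms of the $\LL_i$, $\HH$, and the boundary components, and let $c>0$ be an integer bounding the coefficients. By (\ref{D0}), $A\leq c(\HH+\Delta_++n\LL)$ on $W$. So Proposition \ref{ample} holds with $\epsilon=1/(2cd^2n)$. \qed

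\medskip
Inequality (\ref{sum}) can be tested against [P1]. Take $d=3$ and $n=7$, let $W$ resolve $\Mb$, and let $\FF=T_W$. Then $j=7$ and $u=3$. On the fiber $\tilde C_3$, the degree of $\HH$ is $12$. The degree of $\Delta_+$ is $42$, as there are $21$ unions of a line and a conic, each with two choices of node. So (\ref{sum}) reads $2g(\tilde C_3)-2\geq4$. This is an equality, since $g(\tilde C_3)=3$.

\section{The Varieties $Y_P$}

\subsection{Subvarieties}
We prove Theorem \ref{geo}. The morphism $\tilde B\to Y_P$ is defined over a finitely generated field. Spreading out over $\overline\QQ$ and extending scalars to $\CC$ gives:
\begin{enumerate}
\item[(i.)] a nonsingular irreducible variety $U$, a point $b_0\in U$, and a morphism $\psi:U\to X$ defined over $\overline\QQ$ with $\psi(b_0)=P$;
\item[(ii.)] a smooth projective family $\pi:\mathcal B\to U$ with irreducible fibers, whose fiber over $b_0$ is $\tilde B$;
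\item[(iii.)] a morphism $\phi:\mathcal B\to\Mb$ extending $\tilde B\to Y_P$, with $\ev\circ\phi=\psi\circ\pi$.
\end{enumerate}
The map $\phi$ is generically finite on $\tilde B$ and its image meets $M$. So the same is true on the general fiber of $\pi$. Since $P$ is generic, $\psi$ is dominant.

Over a dense open set $U'\subset U$, choose a subbundle of $T_{U'}$ which maps isomorphically to $\psi^*T_X$. Its preimage under $d\pi$ has rank $2n+\dim B$. Extend this preimage to a subsheaf $\FF\subset T_W$, where $W$ is a nonsingular projective compactification of $\mathcal B$. A vector of $\FF$ killed by $d\phi$ maps to zero in $T_X$, and so is tangent to a fiber of $\pi$. Hence $d\phi$ is generically injective on $\FF$.

Proposition \ref{ample} now applies. On a general fiber $\mathcal B_b$, the class $\LL$ is trivial and $-c_1(\FF)$ restricts to $K_{\mathcal B_b}$. So there is an integer $N>0$ with
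$$h^0\big(\mathcal B_b,\ N(K_{\mathcal B_b}-\epsilon A)\big)>0$$
for general $b\in U$. By upper semicontinuity, the same holds at $b_0$. Since $A$ is big on $\tilde B$, so is $K_{\tilde B}$.

If $B$ is a curve, apply Proposition \ref{main} with $m=1$ and take degrees on a general fiber. These degrees are constant in the family, and $\HH\cdot B=\deg B$. The genus bound follows. \qed

\subsection{Rational points}
Theorem \ref{arith} is a consequence of a geometric statement.

\begin{pr}\label{finite}
Let $n\geq2d+\sqrt{2d}$. Let $Z$ be a nonsingular, irreducible, projective variety with a dominant morphism $\psi:Z\to X$. There are only finitely many rational maps $\phi:Z\dashrightarrow M$ with $\ev\circ\phi=\psi$.
\end{pr}

\begin{proof}
Fix a subsheaf $\FF\subset T_Z$ of rank $2n$ which maps generically isomorphically to $\psi^*T_X$. Every $\phi$ as in the statement is admissible, and $d\phi$ is generically injective on $\FF$. Take $A$ very ample. Proposition \ref{ample} gives
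$$\epsilon\,\phi^*A\ \leq\ -c_1(\FF)+10\LL ,$$
and the right side does not depend on $\phi$. So, for a fixed projective embedding of $Z$, the degree of $\phi^*A$ is bounded by an integer $c$.

A prime divisor of degree $c'$ on $Z$ lies on a hypersurface of degree $c'$ not containing $Z$, namely a general cone over it. Hence $\OO_Z(c)\otimes\phi^*\OO(-A)$ has a nonzero section, and $\phi$ is given by a tuple of sections of $\OO_Z(c)$. The tuples which define maps as in the statement form a locally closed subset $\Sigma$ of a fixed finite dimensional vector space. It suffices to show that all points of an irreducible component of $\Sigma$ define the same map.

Suppose not. Join two points which define different maps by an irreducible curve in $\Sigma$, and let $C$ be its nonsingular projective model. We obtain an admissible map
$$\Phi:Z\times C\dashrightarrow\Mb,\qquad \ev\circ\Phi=\psi\circ\mathrm{pr}_1 .$$
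For general $b\in Z$, the map $\Phi$ is defined along the whole curve $\{b\}\times C$ and is not constant on it. So $\Phi^*A$ has positive degree on this curve.

On the other hand, Proposition \ref{ample} applies to $\Phi$ and the subsheaf $\mathrm{pr}_1^*\FF\subset T_{Z\times C}$. It gives
$$\epsilon\,\Phi^*A\ \leq\ \mathrm{pr}_1^*\big(-c_1(\FF)+10\LL\big).$$
The right side has degree $0$ on $\{b\}\times C$, and these curves cover $Z\times C$. This is a contradiction.
\end{proof}

Let $k$ and $P$ be as in Theorem \ref{arith}, and let $k_0$ be the algebraic closure of $\QQ$ in $k$. Then $k$ is the function field of a nonsingular, projective, geometrically irreducible variety $Z_0$ over $k_0$. The model $Z_0$ can be chosen so that $P\in X(k)$ defines a morphism $Z_0\to X_{k_0}$. This morphism is dominant, because $P$ is generic. The points of $Y^\circ_P(k)$ are the rational maps $Z_0\dashrightarrow M_{k_0}$ over $X_{k_0}$. Distinct maps remain distinct after extending scalars from $k_0$ to $\CC$. So Proposition \ref{finite} proves Theorem \ref{arith}. \qed

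\medskip
A curve over $k$ which is singular at $p_i$ may have no $k$-rational branch there. Such curves can be included at the price of more points.

\begin{pr}
Let $2n\geq5d+\sqrt{2d}$, let $P$ be generic, and let $k\subset \CC$ be a finitely generated field containing its coordinates. Only finitely many geometrically irreducible plane curves of degree $d$ and geometric genus $0$ are defined over $k$ and pass through $p_1,\ldots,p_n$.
\end{pr}

\begin{proof}
Let such a curve have multiplicity $m_i$ at $p_i$. It gives a genus $0$ stable map to the blow-up of $\PP^2$ at $P$. Since $P$ is generic and spaces of stable maps are proper, a genus $0$ stable map of the same class exists for every configuration of $n$ distinct points. Take the points on a nonsingular cubic. The strict transform of the cubic is not rational, so it meets each component of the stable map nonnegatively. Hence $\sum m_i\leq3d$.

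The curve is therefore nonsingular at $2n-3d$ or more of the $p_i$. These points form a generic subconfiguration $P'$ with at least $2d+\sqrt{2d}$ members, and the curve defines a point of $Y^\circ_{P'}(k)$. There are finitely many choices of $P'$, and Theorem \ref{arith} applies to each.
\end{proof}

\subsection{The case $n\leq 2d$}

\begin{pr}\label{sharp}
Let $n\leq2d$, and let $P$ be generic. There is an injective morphism, defined over $\QQ(P)$, from a dense open subset of $\PP^2$ to $Y_P^\circ$.
\end{pr}

\begin{proof}
The curves of degree $d$ with multiplicity at least $d-1$ at a point $q$ form a linear system of dimension $2d$. For $q=(0:0:1)$, their equations are $z\,a(x,y)=b(x,y)$, with $a$ and $b$ of degrees $d-1$ and $d$. If $a$ and $b$ are coprime, the curve is irreducible, is parametrized by projection from $q$, and has $q$ as its only singular point.

So there is a dense open set $\Omega\subset\PP^2\times(\PP^2)^{2d}$, defined over $\QQ$, with the following property. For $(q,p_1,\ldots,p_{2d})\in\Omega$, the $p_i$ differ from $q$, exactly one curve of the system passes through them, and its forms $a,b$ are coprime. Since $P$ is generic, we can add points $p_{n+1},\ldots,p_{2d}\in\PP^2(\QQ)$ so that the fiber of $\Omega$ over $(p_1,\ldots,p_{2d})$ is not empty. Send each $q$ in this fiber to its curve. The point $q$ is recovered as the singular point.
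\end{proof}

\subsection{Interpolation over the ground field}
Let $p_1,\ldots,p_n$ be the tautological points of $\PP^2$ over the field $k=\CC(X)$. Let $d(n)$ be the least degree of a map $f:\PP^1_k\to\PP^2_k$ such that $f(t_i)=p_i$ for some $t_1,\ldots,t_n\in\PP^1(k)$. Thus $f$ and the $t_i$ are given by rational formulas in the points. Over $\overline k$, the least degree is $\lceil(n+1)/3\rceil$.

\begin{pr}\label{interp}
For $n\geq6$,
$$\frac{n-1-\sqrt n}{2}\ <\ d(n)\ \leq\ \Big\lceil\frac n2\Big\rceil .$$
\end{pr}

\begin{proof}
The construction of Proposition \ref{sharp} gives the upper bound. Let $f$ have degree $d=d(n)$. Then $d\geq3$, and $f$ is birational onto its image by L\"uroth's theorem. So $f$ defines a rational section $X\dashrightarrow M$ of $\ev$.

Choose a generic $P'\in(\PP^2)^{n-1}$ and a line $\ell$ such that the section is defined at the general point of $\{P'\}\times\ell$. Forgetting the last marking gives a rational map $\ell\dashrightarrow Y^\circ_{P'}$. It is not constant, since an irreducible curve of degree $d$ does not contain $\ell$. By Theorem \ref{geo}, $n-1<2d+\sqrt{2d}$. If $2d\leq n$, this gives $2d>n-1-\sqrt n$. If $2d>n$, there is nothing to prove.
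\end{proof}

\end{document}
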